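# One can hear the Weil–Petersson class: heat traces and determinants of rough planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the remainder in Kac's three-term heat trace formula is controlled by the $L^2$ modulus of continuity of the unit tangent of the boundary. The lower bound holds for every bounded simply connected planar domain of finite boundary length, and a matching upper bound holds for chord-arc domains. This determines exactly which Jordan domains satisfy Kac's formula. It also shows that a simply connected domain isospectral to a smooth domain has square-integrable boundary curvature. We then prove the Polyakov–Alvarez formula for every rectifiable Jordan domain: the determinant of the Laplacian is nonzero precisely when the boundary is a Weil–Petersson curve. Finally, we remove the smoothness hypothesis from Wang's identity between Loewner energy and determinants.

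## 1. Introduction

Let $\Omega\subset\mathbb C$ be a bounded simply connected domain with area $A$ and Dirichlet heat trace $Z(t)=\sum_je^{-t\lambda_j}$. Let $f:\mathbb D\to\Omega$ be conformal, and put
$$\Omega_r=f(r\mathbb D),\qquad L=\lim_{r\uparrow1}\operatorname{length}(\partial\Omega_r)\in(0,\infty].$$
For a Jordan domain, $L$ is the length of the boundary. In general, slits count twice.

If $L<\infty$, then $f|_{\partial\mathbb D}$ has an arclength reparametrization $\gamma:\mathbb R/L\mathbb Z\to\mathbb C$, with unit tangent $\tau=\gamma'$. Define
$$R(t)=Z(t)-\frac{A}{4\pi t}+\frac{L}{8\sqrt{\pi t}}-\frac16,\qquad Q(\delta)=\sup_{|h|\le\delta}\int_0^L|\tau(s+h)-\tau(s)|^2ds .$$

A Jordan curve is *$\Lambda$-chord-arc* if any two of its points $x,y$ are joined by a subarc of length at most $\Lambda|x-y|$. It is *Weil–Petersson* if $f''/f'\in L^2(\mathbb D)$. This is equivalent to finiteness of its Loewner energy $I^L$ [W1]. Such curves may contain infinite spirals.

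### Previous results

*Heat trace.* For smooth boundaries, $R(t)=O(\sqrt t)$ [Ka, MS]. Expansions for curvilinear polygons are due to Nursultanov–Rowlett–Sher [NRS], Krusell [Kr], who allows slits, and Looi–Sher [LS]. For Lipschitz domains two terms are known, by Brown [Br]; see [FL, Ke] for recent extensions. Lu and Rowlett [LR] proved that one can hear the presence of corners among piecewise smooth simply connected domains.

*Determinants.* The Polyakov–Alvarez formula is known for smooth boundaries [Al, OPS] and for finitely many corners or slits [AKR, Kr]. Park, Pfeffer and Sheffield [PPS] treat Lipschitz conformal factors on closed surfaces, and raise the question of factors that merely have finite Dirichlet energy.

Wang [W1, Theorem 7.3] expressed $I^L$ through determinants of Laplacians. She restricted the identity to $C^\infty$ curves because the determinants and their variation formula required boundary regularity. The restriction remains in her 2026 survey [W2]. Weil–Petersson curves have many other descriptions, including Bishop's condition $\tau\in H^{1/2}$ [Bi]. To my knowledge, none is in terms of the Dirichlet spectrum.

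### New results

**Theorem 1.** There are absolute constants $c,C>0$ such that the following hold for every bounded simply connected $\Omega$.

(a) $\displaystyle\lim_{t\to0}\frac{A-4\pi tZ(t)}{\sqrt t}=\frac{\sqrt\pi}2L$, also when $L=\infty$.

(b) If $L<\infty$, then $R(t)\ge c\,Q(\sqrt t)/\sqrt t$ for all sufficiently small $t$.

(c) If $\partial\Omega$ is a $\Lambda$-chord-arc curve, then $R(t)\le C\Lambda^2Q(\sqrt t)/\sqrt t$ for all $t>0$.

By Weyl's law and (a), the spectrum determines $A$ and $L$, and hence $R$ when $L<\infty$.

**Corollary 2.** For a rectifiable Jordan domain:

1. Kac's formula $R(t)\to0$ holds if and only if $Q(\delta)=o(\delta)$.
2. For $\frac12\le a<1$, we have $\int_0^1|R(t)|\,t^{\frac12-a}\frac{dt}t<\infty$ if and only if $\tau$ belongs to the Sobolev space $H^a$.
3. $R(t)=O(\sqrt t)$ if and only if $\tau\in H^1$.

Moreover, suppose that an arbitrary bounded simply connected domain is isospectral to a smooth bounded planar domain. Then $L<\infty$ and $\tau\in H^1$. In particular, $\gamma\in C^{1,1/2}$.

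For $L<\infty$, and with $\gamma_E$ denoting Euler's constant, define
$$\begin{aligned}-\log\det\Delta_\Omega&=\lim_{\varepsilon\to0}\left[\int_\varepsilon^\infty Z\,\frac{dt}t-\frac A{4\pi\varepsilon}+\frac L{4\sqrt{\pi\varepsilon}}+\frac{\log\varepsilon+\gamma_E}6\right]\\&=\int_0^1R\,\frac{dt}t+\int_1^\infty Z\,\frac{dt}t-\frac A{4\pi}+\frac L{4\sqrt\pi}+\frac{\gamma_E}6 .\end{aligned}\tag{1}$$
By Theorem 1(b), this exists in $(-\infty,\infty]$. When it is finite, the Mellin transform continues $\zeta(s)=\sum\lambda_j^{-s}$ meromorphically to $\operatorname{Re}s>0$, and (1) equals $\lim_{s\downarrow0}(\zeta(s)-\frac16)/s$. So (1) is the usual $\zeta'(0)$ for smooth domains.

**Theorem 3.** For every rectifiable Jordan domain,
$$\log\det\Delta_{\mathbb D}-\log\det\Delta_\Omega=\frac1{12\pi}\int_{\mathbb D}\left|\frac{f''}{f'}\right|^2+\frac13\log|f'(0)|\tag{2}$$
in $(-\infty,\infty]$. An arbitrary bounded Jordan domain has Weil–Petersson boundary if and only if there are constants $a,b$ with
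$$\int_0^1\left|Z(t)-\frac at-\frac b{\sqrt t}-\frac16\right|\frac{dt}t<\infty .\tag{3}$$

Now let $G$ be a smooth conformal metric on $\widehat{\mathbb C}$. For a rectifiable Jordan curve $\Gamma$, let $L_G$ be its $G$-length and $Z_\Gamma$ the Dirichlet heat trace of $(\widehat{\mathbb C}\setminus\Gamma,G)$. Put
$$\mathcal H(\Gamma)=\lim_{\varepsilon\to0}\left[\int_\varepsilon^\infty Z_\Gamma\frac{dt}t-\frac{\operatorname{Vol}_G(\widehat{\mathbb C})}{4\pi\varepsilon}+\frac{L_G}{2\sqrt{\pi\varepsilon}}+\frac{\log\varepsilon+\gamma_E}3\right].$$
For smooth $\Gamma$, this is $-\log\det_\zeta\Delta_{\widehat{\mathbb C}\setminus\Gamma,G}$.

**Theorem 4.** For every rectifiable Jordan curve $\Gamma$ the limit exists in $(-\infty,\infty]$, and
$$I^L(\Gamma)=12\big(\mathcal H(\Gamma)-\mathcal H(S^1)\big).$$

### Method

Krusell [Kr] handles singular boundary points without a parametrix. She localizes Brownian motion to patches and uses monotonicity to trap the heat kernel between exactly computable models. She then obtains the determinant from a time cutoff as in (1), with estimates uniform in a parameter.

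We also use Brownian motion and a time cutoff. We replace the Brownian loop by its convex hull. The hull can be treated exactly by the Blaschke–Santaló–Hadwiger containment argument [Sa]. The error is a nonnegative integer-valued count. On each boundary patch we compare its integral with arclength minus chord length, a quantity that is also central in [Bi].

## 2. Preliminaries

The symbols $\lesssim$ and $\asymp$ hide absolute constants unless stated otherwise.

### The modulus $Q$

Set
$$D(\delta)=\int_0^L\left(1-\frac{|\gamma(s+\delta)-\gamma(s)|}\delta\right)ds .$$
Write $\tau=\sum\tau_ne^{2\pi ins/L}$, so that $\tau_0=0$ and $\sum|\tau_n|^2=1$. Since $1-x\asymp1-x^2$ on $[0,1]$, Parseval's identity gives
$$D(\delta)\asymp L\sum_n|\tau_n|^2\min\{1,(n\delta/L)^2\}\asymp Q(\delta).\tag{4}$$
For the lower bound on $Q$, average over $h\in[0,\delta]$. It follows that:

- $Q(\lambda\delta)\lesssim(1+\lambda^2)Q(\delta)$;
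- $Q(\delta)\gtrsim\delta^2/L$ for $\delta\le L$, and $Q(\delta)\asymp L$ for $\delta\ge L$;
- for $0<a<1$, $\tau\in H^a$ if and only if $\int_0^1Q(\delta)\delta^{-1-2a}d\delta<\infty$;
- $\tau\in H^1$ if and only if $Q(\delta)=O(\delta^2)$.

### Integral geometry

Let $dg=dx\,d\theta/2\pi$ be the invariant measure on motions $g(z)=x+e^{i\theta}z$. Let $d\ell$ be the invariant measure on unoriented lines, normalized so that Crofton's formula reads $\int\#(\ell\cap\alpha)\,d\ell=2\operatorname{length}(\alpha)$.

Throughout, $K$ is a continuum of diameter $d$ whose convex hull $\widehat K$ has nonempty interior and perimeter $p$. Its mean width is $p/\pi\le d$.

For almost every $g$, a rectifiable curve meets $\partial(g\widehat K)$ in finitely many transversal crossings. For a rectifiable Jordan curve $\Gamma=\partial\Omega$, denote their number by $2N(g)$. We use the formulas of Poincaré and Blaschke [Sa, Fe]:
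$$\int N\,dg=\frac{Lp}\pi,\qquad\int\chi(\overline\Omega\cap g\widehat K)\,dg=A+|\widehat K|+\frac{Lp}{2\pi}.\tag{5}$$
The first holds for any rectifiable arc, with $N$ equal to half the number of crossings. We use the second only for smooth $\Gamma$, where both sets have positive reach.

### Brownian loops

Let $(B_u)_{0\le u\le1}$ be the bridge from $0$ to $0$ of planar Brownian motion with generator $\partial_x^2+\partial_y^2$, and let $\mathcal B$ be its range. The Feynman–Kac formula and rotation invariance give
$$4\pi tZ(t)=\mathbb E\,|\{x:x+\sqrt t\mathcal B\subset\Omega\}|=\mathbb E\,|\{g:g(\sqrt t\mathcal B)\subset\Omega\}|.\tag{6}$$
All moments of $\operatorname{diam}\mathcal B$ are finite. In this normalization (see [Go]),
$$\mathbb E\max_{k\in\mathcal B}k\cdot v=\frac{\sqrt\pi}2|v|,\qquad\mathbb E\operatorname{per}\widehat{\mathcal B}=\pi^{3/2},\qquad\mathbb E|\widehat{\mathcal B}|=\frac{2\pi}3.\tag{7}$$

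We use two further standard facts.

- *Support.* With positive probability, $B$ stays within any prescribed uniform distance of any given loop based at $0$.
- *Crossing.* A Brownian loop that starts off a Jordan curve and hits it almost surely visits both sides. Indeed, it immediately surrounds the first hitting point by arbitrarily small closed curves.

### Equipotentials

If $L<\infty$, then $f$ is continuous on $\overline{\mathbb D}$ and absolutely continuous on $\partial\mathbb D$, and $f'(r\,\cdot)\to f'$ in $L^1(\partial\mathbb D)$ [Po]. So the arclength parametrizations of $\partial\Omega_r$ converge locally uniformly to $\gamma$. Together with (6), this gives, as $r\uparrow1$,
$$A_r\to A,\quad L_r\to L,\quad D_r(\delta)\to D(\delta),\quad Z_r(t)\uparrow Z(t),\quad R_r(t)\to R(t).\tag{8}$$

## 3. The lower bound

Assume first that $\Gamma=\partial\Omega$ is a smooth Jordan curve.

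If $N(g)\ge1$, then $\partial(g\widehat K)$ cuts $\Omega$ along $N$ disjoint crosscuts into $N+1$ Jordan domains. Let $n_{\rm in}$ of these *pieces* lie inside $g\widehat K$ and $n_{\rm out}$ outside. The inner pieces have disjoint closures, so $\chi(\overline\Omega\cap g\widehat K)=n_{\rm in}$. Define
$$X(g)=N-n_{\rm in}+\mathbf 1_{\{gK\subset\Omega\}}=n_{\rm out}-1+\mathbf 1_{\{gK\subset\Omega\}}\ge0 .$$

If $N(g)=0$, put $X(g)=0$. In that case $\overline\Omega$ and $g\widehat K$ are nested or disjoint. So for almost every $g$,
$$\mathbf 1_{\{gK\subset\Omega\}}=\chi(\overline\Omega\cap g\widehat K)-N+X-\mathbf 1_{\{\Omega\subset g\widehat K\}} .$$
Take $K=\sqrt t\mathcal B$, integrate, and use (5)–(7). This gives the exact formula
$$4\pi tR(t)=\mathbb E\int X\,dg-\mathbb E\,|\{g:\Omega\subset g\widehat K\}| .\tag{9}$$
Write $d_\Omega=\operatorname{diam}\Omega$. The last term is at most
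$$\mathbb E\big[|\widehat K|\mathbf 1_{\{d\ge d_\Omega\}}\big]\le \mathbb E[d^4]/d_\Omega^2\lesssim t^2/d_\Omega^2 .$$

Say that $K$ has a *$\delta$-pocket* if, after a rigid motion, $\widehat K$ lies in the closed upper half-plane and contains the rectangle $P=[-3\delta,3\delta]\times[0,\delta]$, while $K\cap P=\varnothing$.

**Lemma 5.** If $K$ has a $\delta$-pocket and $d_\Omega>2d$, then $\int X\,dg\ge\delta D(\delta)/2\pi$.

*Proof.* Put $K$ in the position just described.

Let $\ell$ be a line transversal to $\Gamma$. An *excursion* from $\ell$ is a subarc $\alpha$ of $\Gamma$ that meets $\ell$ exactly at its two endpoints. It is *short* if its length is at most $\delta$. Together with its chord, $\alpha$ bounds a Jordan domain $J_\alpha$. Call $\alpha$ *convex* if $\Omega$ and $J_\alpha$ lie locally on the same side of $\alpha$, and *concave* otherwise.

For generic $g$, consider the short excursions from $g(\mathbb R)$ whose initial point lies in $g([-\delta,\delta])$. Their chords lie in $\partial(g\widehat K)$. Let $e_-(g)$ count the convex ones on the side opposite to $g\widehat K$. Let $e_+(g)$ count the concave ones on the same side as $g\widehat K$.

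*Step 1: $X\ge e_-$.* Let $\alpha$ be counted by $e_-$. The outer piece bordering $\alpha$ meets $J_\alpha$ and avoids $\partial J_\alpha$, so it lies in $J_\alpha$.

Distinct such arcs $\alpha,\alpha'$ border distinct pieces. Otherwise each open arc would lie in the other's domain $J$, and each would reach strictly farther from the line than the other.

All these pieces lie within distance $\delta$ of $g\widehat K$. Since $d_\Omega>2d\ge d+2\delta$, there is at least one more outer piece. So $n_{\rm out}-1\ge e_-$ whenever $e_->0$.

*Step 2: $X\ge e_+$.* If $\alpha$ is counted by $e_+$, then $\overline{J_\alpha}\subset gP$, and $\alpha$ is one of the $N$ arcs of $\Gamma\cap g\widehat K$.

For an inner piece $U$, let $\deg U$ be the number of these $N$ arcs that border $U$. Let $e(U)$ be the number among them that are counted by $e_+$. Then
$$N-n_{\rm in}=\sum_U(\deg U-1),\qquad e_+=\sum_Ue(U).$$
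We have $e(U)\le\deg U-1$ unless every arc bordering $U$ is counted.

In that exceptional case, concavity gives
$$U=\operatorname{int}(g\widehat K)\setminus\bigcup_{\alpha\subset\partial U}\overline{J_\alpha}.$$
As $gK$ avoids $gP$, we get $gK\subset\overline U\setminus\Gamma\subset\Omega$. This can happen for at most one $U$, and the indicator in $X$ then supplies the missing $1$.

*Step 3: integration.* Let $S(\ell)$ be the number of short excursions from $\ell$. A motion is determined by an oriented line and a position along it. Each short excursion is counted in $e_++e_-$ for exactly one orientation of its line, and for an interval of positions of length $2\delta$. Therefore
$$2\int X\,dg\ge\frac{2\delta}{2\pi}\int S\,d\ell .$$

Suppose $\ell$ crosses $\gamma([s,s+\delta])$ exactly $n_s$ times and its chord $c_s\in\{0,1\}$ times. These numbers have the same parity. The arc therefore contains $(n_s-1)_+\ge(n_s-c_s)/2$ excursions, all of them short. A given excursion lies in the arc for a set of $s$ of measure at most $\delta$. By Crofton's formula,
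$$\delta\int S\,d\ell\ge\int_0^L\big(\delta-|\gamma(s+\delta)-\gamma(s)|\big)ds=\delta D(\delta).\qquad\square$$

With positive probability, $\mathcal B$ has a $1$-pocket and diameter below an absolute constant. To see this, fix a large $b$. By the support property, with positive probability $\mathcal B$ is within Hausdorff distance $1$ of the broken line through $-b-ib$, $0$, $b-ib$.

On this event, the lowest point $q$ of $\widehat{\mathcal B}$ on the imaginary axis is within $1$ of $-ib$, so it is at distance at least $b/2$ from $\mathcal B$. Extreme points of the hull belong to $\mathcal B$. Hence $q$ lies on an edge extending at least $b/2$ in both directions. This edge lies in $\{\operatorname{Im}z\ge-b-1\}$, so it is nearly horizontal. The triangle spanned by the edge and $0$ contains the required rectangle at $q$.

Now (9) and Lemma 5 give, for all $t>0$,
$$R(t)\ge c\,\frac{D(\sqrt t)}{\sqrt t}\,\mathbf 1_{\{\sqrt t<c\,d_\Omega\}}-\frac{Ct}{d_\Omega^2}.\tag{10}$$
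The constants are absolute. By (8), the inequality extends to every bounded simply connected domain with $L<\infty$.

For small $t$ we have $D(\sqrt t)/\sqrt t\gtrsim\sqrt t/L$, so the last term of (10) can be absorbed. Together with (4), this proves **Theorem 1(b)**.

## 4. The upper bound

Let $\Gamma=\partial\Omega$ be a rectifiable Jordan curve. Define
$$Y(g)=N(g)-\mathbf 1_{\{gK\cap\Gamma\ne\varnothing\}}\quad\text{if }N(g)\ge1,$$
and $Y(g)=0$ otherwise. Then $Y\ge0$, and
$$\mathbf 1_{\{gK\cap\Gamma\ne\varnothing\}}\ge N-Y,\qquad\text{with equality if }d<\operatorname{diam}\Gamma.\tag{11}$$

We also have
$$|\{g:gK\cap\overline\Omega\ne\varnothing\}|\le A+|\widehat K|+\frac{Lp}{2\pi}.$$
To see this, apply (5) to $\Omega_r$ and the closed $\eta$-neighbourhood of $\widehat K$, noting that $\chi\ge1$ for almost every nonempty intersection. Then let $r\uparrow1$ and $\eta\downarrow0$.

Since $K$ is connected, $gK\subset\Omega$ exactly when $gK$ meets $\overline\Omega$ and misses $\Gamma$. Subtracting the integral of (11), and taking $K=\sqrt t\mathcal B$, we obtain
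$$4\pi tR(t)\le\mathbb E\int Y\,dg.\tag{12}$$

**Lemma 6.** If $\Gamma$ is $\Lambda$-chord-arc, then $\int Y\,dg\lesssim d\,Q(4\Lambda d)$.

*Proof.* Put $h=4\Lambda d$. If $h\ge L$, use $\int Y\le\int N\le Ld$ and $Q(h)\asymp L$. So assume $h<L$.

Let $\mathcal G_s$ be the set of $g$ with $\Gamma\cap g\widehat K\subset\gamma((s,s+h))$. If $\gamma(u)\in g\widehat K$, the chord-arc condition gives $\Gamma\cap g\widehat K\subset\gamma([u-h/4,u+h/4])$. Hence
$$\frac h2\int Y\,dg\le\int_0^L\int_{\mathcal G_s}Y\,dg\,ds.\tag{13}$$

Fix $s$ and put $v=\gamma(s+h)-\gamma(s)\ne0$. Extend the patch periodically by
$$\tilde\gamma(u+kh)=\gamma(u)+kv,\qquad u\in[s,s+h],\ k\in\mathbb Z .$$
The extended curve need not be simple.

For almost every $g$, the components of $\tilde\gamma^{-1}(g\widehat K)$ form a finite family $F(g)$ of intervals. For $F\subset F(g)$, put
$$y(F)=\#F-\mathbf 1_{\{\tilde\gamma(I)\cap gK\neq\varnothing\text{ for some }I\in F\}}.$$
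This function is nonnegative and superadditive on disjoint subfamilies. The translates $g-kv$ that belong to $\mathcal G_s$ correspond to disjoint subfamilies, on which $y$ equals $Y(g-kv)$. Integrating over motions modulo translation by $v\mathbb Z$ therefore gives
$$\int_{\mathcal G_s}Y\,dg\le\int_{\mathrm{mod}\ v}\Big(\#F(g)-\mathbf 1_{\{gK\cap\tilde\gamma(\mathbb R)\ne\varnothing\}}\Big)dg .$$
By Poincaré's formula, the first term integrates to $hp/\pi$.

For the second term, rotate the plane so that $v>0$. Let $H$ be the component of $\mathbb C\setminus\tilde\gamma(\mathbb R)$ that contains a lower half-plane. It is $v$-periodic, and it is contained in another lower half-plane.

Let $a$ and $b$ be lowest and highest points of $e^{i\theta}K$. If $x+a\in H$ and $x+b\notin H$, then the connected set $x+e^{i\theta}K$ meets $\tilde\gamma(\mathbb R)$. The area of such $x$ in $\mathbb C/v\mathbb Z$ is at least
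$$\int_{\mathbb C/v\mathbb Z}\big(\mathbf 1_H(x+a)-\mathbf 1_H(x+b)\big)dx=|v|\operatorname{Im}(b-a).$$
The average of this over $\theta$ is $|v|p/\pi$.

Thus $\int_{\mathcal G_s}Y\,dg\le(h-|v|)p/\pi$. Inserting this in (13) gives $\int Y\,dg\le2d\,D(h)$. $\square$

Apply the lemma to $K=\sqrt t\mathcal B$, using $Q(\lambda\delta)\lesssim(1+\lambda^2)Q(\delta)$ and the moments of $\operatorname{diam}\mathcal B$. We get
$$\frac1{4\pi t}\,\mathbb E\int Y\,dg\lesssim\Lambda^2\frac{Q(\sqrt t)}{\sqrt t}\qquad(t>0).\tag{14}$$
With (12), this proves **Theorem 1(c)**.

## 5. The boundary length is audible

We prove **Theorem 1(a)**. Put
$$E_\varepsilon=\{x:x+\varepsilon\mathcal B\subset\Omega\},\qquad V(\varepsilon)=\mathbb E|\Omega\setminus E_\varepsilon| .$$
By (6), we must show that $V(\varepsilon)/\varepsilon\to\sqrt\pi L/2$.

**The case $L=\infty$.** With positive probability, $B$ contains a closed subpath that avoids the disc of radius $3$ about $0$ and winds around it. Since $\Omega$ is simply connected, it follows that
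$$V(\varepsilon)\gtrsim|\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)<3\varepsilon\}| .$$

Take the union of the closed squares of the $\varepsilon$-grid that are contained in $\Omega$. Let $\Omega^\varepsilon$ be the component of its interior containing $f(0)$. This domain is simply connected. Each of its boundary edges belongs to a square in $\Omega$ whose points are all within $3\varepsilon$ of $\partial\Omega$. Hence $L(\Omega^\varepsilon)\lesssim V(\varepsilon)/\varepsilon$.

By Carathéodory's kernel theorem, the normalized Riemann maps of $\Omega^\varepsilon$ converge locally uniformly to $f$. Lengths of equipotentials increase with $r$, so $\liminf L(\Omega^\varepsilon)\ge L_r$ for every $r<1$. Thus $V(\varepsilon)/\varepsilon\to\infty$.

**The case $L<\infty$.** Inequality (10) gives $\limsup V(\varepsilon)/\varepsilon\le\sqrt\pi L/2$.

For the reverse inequality, let $d_{\rm in}(x,y)$ be the infimum of the diameters of curves joining $x$ to $y$ in $\Omega$. Let $\varphi\ge0$ be bounded and $d_{\rm in}$-Lipschitz. For $k\in\mathcal B$ we have $E_\varepsilon+\varepsilon k\subset\Omega$, and so
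$$\int_{\Omega\setminus E_\varepsilon}\varphi\ge\int_{E_\varepsilon}\big(\varphi(x+\varepsilon k)-\varphi(x)\big)dx .$$
The integrand on the right is $O(\varepsilon\operatorname{diam}\mathcal B)$. By dominated convergence, the right side divided by $\varepsilon$ tends to $k\cdot\int_\Omega\nabla\varphi$.

Apply this to finitely many such functions with $\sum\varphi_j\le1$, choosing the best $k$ for each. Fatou's lemma and (7) give
$$\liminf_{\varepsilon\to0}\frac{V(\varepsilon)}\varepsilon\ge\frac{\sqrt\pi}2\sum_j\Big|\int_\Omega\nabla\varphi_j\Big|.\tag{15}$$

The map $f^{-1}$ is uniformly continuous for $d_{\rm in}$. Otherwise, a Hausdorff limit of preimages of curves would be a nondegenerate continuum in $\overline{\mathbb D}$ on which $f$ is constant. This is impossible, because $f$ is injective in $\mathbb D$ and nonconstant on boundary arcs.

Let $(\psi_j)$ be a finite continuous partition of unity on $\overline{\mathbb D}$, and put
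$$\varphi_j(x)=\inf_{y\in\Omega}\big[\psi_j(f^{-1}(y))+m\,d_{\rm in}(x,y)\big].$$
These functions are admissible in (15), and they converge uniformly to $\psi_j\circ f^{-1}$ as $m\to\infty$. The divergence theorem on $\Omega_r$, with $r\uparrow1$, then shows that
$$\Big|\int_\Omega\nabla\varphi_j\Big|\to\Big|\int_{\partial\mathbb D}\psi_j\,df\Big|\qquad(m\to\infty).$$
The supremum of $\sum_j|\int\psi_j\,df|$ over partitions of unity is the total variation $L$. This completes the proof of Theorem 1. $\square$

## 6. Regularity and the Polyakov–Alvarez formula

**Lemma 7.** Let $\Gamma$ be a rectifiable Jordan curve with $Q(\delta)=o(\delta)$. Then $\Gamma$ is chord-arc. Moreover, there are smooth, uniformly chord-arc Jordan curves $\Gamma_n$ that converge uniformly to $\Gamma$ as parametrized curves and satisfy $L_n\to L$ and $Q_n\lesssim Q$.

*Proof.* Let $\gamma_n$ be the convolution of $\gamma$ with a standard mollifier supported in $[-1/n,1/n]$. Convolution does not increase the $L^2$ modulus of continuity. So for $F=\tau$ or $F=\gamma_n'$, and any interval $I$ of length $\delta\le L$,
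$$\frac1\delta\int_I|F|^2-\Big|\frac1\delta\int_IF\Big|^2=\frac1{2\delta^2}\iint_{I\times I}|F(x)-F(y)|^2\le\frac{Q(\delta)}\delta.\tag{16}$$
The same variance identity, weighted by the mollifier, gives $0\le1-|\gamma_n'|^2\lesssim nQ(2/n)\to0$. In particular $L_n\to L$.

By (16), there is $\delta_0>0$ such that $\gamma$, and $\gamma_n$ for large $n$, send parameters at distance $\delta\le\delta_0$ to points at distance at least $\delta/2$. Parameters at distance at least $\delta_0$ in $\mathbb R/L\mathbb Z$ have uniformly separated images, by injectivity of $\gamma$ and uniform convergence. So all these curves are uniformly bi-Lipschitz, and hence uniformly chord-arc.

Finally, apply the identity in (16) to the unit tangent $T_n$ of $\Gamma_n$ in arclength, and integrate over the position of $I$. This gives
$$D_n(\delta)\le\frac1{2\delta}\int_0^{L_n}\int_{|s'-s|\le\delta}|T_n(s)-T_n(s')|^2ds'\,ds .$$
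Since $\frac12\le|\gamma_n'|\le1$, a change of variables bounds the right side by $8Q(2\delta)$. Now use (4). $\square$

**Proof of Corollary 2.** By Theorem 1(b) and the consequences of (4), each condition on $R$ implies the corresponding geometric condition.

Conversely, each geometric condition implies $Q(\delta)=o(\delta)$. For $\tau\in H^{1/2}$, this follows from $Q(\delta)/\delta\lesssim\int_\delta^{2\delta}Q(u)u^{-2}du$. By Lemma 7 the boundary is chord-arc, so parts (b) and (c) of Theorem 1 give the condition on $R$.

For the last assertion, suppose the smooth domain has $k$ holes. Theorem 1(a) shows that the two boundary lengths agree. The smooth expansion [MS] then gives $R(t)=-k/6+O(\sqrt t)$. Theorem 1(b) forces $k=0$ and $Q(\delta)=O(\delta^2)$. $\square$

**Proof of Theorem 3.** Denote the left side of (2) by $\mathcal D(\Omega)$ and the right side by $\mathcal P(f)$. For smooth domains, $\mathcal D=\mathcal P$. This is the classical Polyakov–Alvarez formula [Al, OPS] for the harmonic conformal factor $\log|f'|$.

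*The inequality $\mathcal D\le\mathcal P$.* By (10), the functions $R_r(t)/t$ are bounded below uniformly for $r\ge\frac12$. Fatou's lemma in (1), together with (8), gives
$$\mathcal D(\Omega)\le\liminf_{r\uparrow1}\mathcal D(\Omega_r)=\lim_{r\uparrow1}\mathcal P(f(r\,\cdot))=\mathcal P(f).$$

*The inequality $\mathcal P\le\mathcal D$.* We may assume $\mathcal D(\Omega)<\infty$. Theorem 1(b) then gives
$$\int_0^\infty\frac{Q(\sqrt t)}{\sqrt t}\frac{dt}t<\infty,\tag{17}$$
where convergence at infinity holds because $Q\le4L$. So Lemma 7 applies. Let $\Omega^{(n)}$ be the domain bounded by $\Gamma_n$.

By winding numbers, a compact set on either side of $\Gamma$ eventually lies on the same side of $\Gamma_n$. Since $\Gamma$ has zero area, $A_n\to A$. The crossing property and (6) give $Z_n(t)\to Z(t)$ for each $t$.

By (10), Theorem 1(c) and Lemma 7, there is a constant $C'$ independent of $n$ such that
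$$-C't\le R_n(t)\le C'\,Q(\sqrt t)/\sqrt t .$$
Also, $Z_n$ is bounded by the heat trace of a fixed large disc. By (17) and dominated convergence in (1), $\mathcal D(\Omega^{(n)})\to\mathcal D(\Omega)$.

The normalized Riemann maps $f_n$ of $\Omega^{(n)}$ converge locally uniformly to $f$, by the kernel theorem. Fatou's lemma now gives
$$\mathcal P(f)\le\liminf\mathcal P(f_n)=\mathcal D(\Omega).$$
This proves (2).

The argument also shows that $\mathcal P(f_n)\to\mathcal P(f)$. Convergence of norms together with locally uniform convergence gives, for every rectifiable Weil–Petersson curve,
$$f_n''/f_n'\to f''/f'\quad\text{in }L^2(\mathbb D).\tag{18}$$

*The criterion (3).* Weil–Petersson curves are rectifiable [Bi], so for them (2) and (10) imply (3).

Conversely, (3) implies that $Z(t)-a/t-b/\sqrt t-1/6\to0$ along some sequence $t\to0$. By (6), $4\pi tZ(t)\to A$, so $a=A/4\pi$. Theorem 1(a) then gives $L<\infty$ and $b=-L/(8\sqrt\pi)$. Thus $\mathcal D(\Omega)<\infty$, and (2) gives $f''/f'\in L^2(\mathbb D)$. $\square$

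## 7. The Loewner energy

We prove **Theorem 4** using three published facts.

- The identity holds for smooth curves, and $\mathcal H$ takes the same value on all circles [W1, Theorem 7.3].
- The convergence (18) implies $I^L(\Gamma_n)\to I^L(\Gamma)$. Indeed, (18) implies convergence in the Weil–Petersson topology, in which the universal Liouville action $\pi I^L$ is continuous ([TT, Chapter 2 and Appendix A]; [W1, Section 8]).
- The Brownian loop measure is conformally invariant ([LW]; see also [APPS]). We use this in the form (19) below.

Choose a Möbius coordinate in which $\Gamma\subset\{|z|<M\}$ and $\operatorname{diam}\Gamma>1$. All curves in this section have these two properties. Write $G=e^{2\sigma}|dz|^2$. Implied constants may now depend on $G$ and $M$.

Let $\mu$ be the measure on loops $x+\rho B$ induced by $dx\,\frac{d\rho}{2\pi\rho^3}\,d\mathbb P$. The $G$-duration of a loop is $T=\rho^2\int_0^1e^{2\sigma(x+\rho B_u)}du$. For open $U\subset\widehat{\mathbb C}$,
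$$\int_\varepsilon^\infty Z_{U,G}(t)\frac{dt}t=\mu(\text{loop}\subset U,\ T>\varepsilon).\tag{19}$$

**Step 1: decomposition.** Call a loop *large* if it has Euclidean diameter at least $1$ and meets $\{|z|\le M\}$. Call it *small* otherwise. Then
$$\begin{aligned}\int_\varepsilon^\infty Z_\Gamma\frac{dt}t={}&\mu(\text{small},\,T>\varepsilon)+\mu(\text{large, avoids }\Gamma,\,T>\varepsilon)\\&-\mu(\operatorname{diam}<1,\text{ hits }\Gamma,\,T>\varepsilon).\end{aligned}\tag{20}$$

The first term does not depend on $\Gamma$. It is finite by (19), since each small loop lies in $\{|z|<M+1\}$ or in $\{|z|>M\}$.

The second term increases to a finite limit $b(\Gamma)$ as $\varepsilon\downarrow0$. Indeed, a loop avoiding $\Gamma$ lies either in $\{|z|<M\}$ or outside a fixed closed disc in $\Omega$. Each of these two spherical discs carries finite mass of large loops, because their spherical diameters are bounded below.

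By (11), the mass subtracted in (20) is the integral of $N-Y$ over $\{\operatorname{diam}<1,\ T>\varepsilon\}$. Here $N$ and $Y$ are computed for the range of the loop.

**Step 2: the integral of $N$.** Let $d=\operatorname{diam}\mathcal B$, and let $\nu$ be the unit normal of $\partial\widehat{\mathcal B}$. The area formula for the map $(s,c)\mapsto\gamma(s)-\rho c$ gives
$$\int_{\operatorname{diam}<1,\,T>\varepsilon}N\,d\mu=\frac1{4\pi}\int_0^L\mathbb E\int_{\partial\widehat{\mathcal B}}|\tau(s)\cdot\nu(c)|\,J\,|dc|\,ds,$$
where
$$J=\int_0^{1/d}\mathbf 1_{\{T>\varepsilon\}}\frac{d\rho}{\rho^2}$$
and $T$ is the duration of the loop $z+\rho(B-c)$ with $z=\gamma(s)$.

We expand the threshold in $\rho$, as in [PPS]. Put
$$a=e^{-\sigma(z)}\sqrt\varepsilon,\qquad\beta=\nabla\sigma(z)\cdot\Big(\int_0^1B_u\,du-c\Big),$$
so that $|\beta|\lesssim d$. The condition $T>\varepsilon$ reads $\rho F(\rho)>a$. For $\rho<1/d$, the function $F$ satisfies $F\asymp1$ and, by Taylor's formula, $F(\rho)=1+\rho\beta+O(\rho^2d^2)$.

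If $ad$ is below a small constant, the condition therefore holds for $\rho>\rho_+$ and fails for $\rho<\rho_-$, where $\rho_\pm=a-a^2\beta\pm Ca^3d^2$. Consequently
$$J=a^{-1}+\beta-d+O(ad^2).$$
This also holds when $ad$ exceeds that constant, since then $J$, $a^{-1}$, $\beta$ and $d$ are all $O(ad^2)$.

The $\beta$ term has zero expectation, by the symmetry $(B,c)\mapsto(-B,-c)$. Also, $\int|\tau\cdot\nu|\,|dc|$ is twice the width of $\mathcal B$ perpendicular to $\tau$, and its mean is $2\sqrt\pi$. By rotation invariance, there is an absolute constant $c_1$ such that
$$\int_{\operatorname{diam}<1,\,T>\varepsilon}N\,d\mu=\frac{L_G}{2\sqrt{\pi\varepsilon}}-c_1L+O(L\sqrt\varepsilon).\tag{21}$$

**Step 3: a formula for $\mathcal H$.** Since $Y\ge0$, its integral increases, as $\varepsilon\downarrow0$, to $\int_0^\infty y_\Gamma(t)\,dt/t$. With $K=\sqrt t\mathcal B$, and using (5) and (11),
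$$\begin{aligned}4\pi t\,y_\Gamma(t)&=\mathbb E\Big[\mathbf 1_{\{\operatorname{diam}K<1\}}\int Y\,dg\Big]\\&=\mathbb E\Big[\mathbf 1_{\{\operatorname{diam}K<1\}}\Big(\frac{Lp}\pi-|\{g:gK\cap\Gamma\ne\varnothing\}|\Big)\Big].\end{aligned}\tag{22}$$

For a smooth curve, $\mathcal H$ is finite, and $\int y_\Gamma\,dt/t$ is finite by (14). It follows from (20) and (21) that
$$\mu(\text{small},\,T>\varepsilon)-\frac{\operatorname{Vol}_G(\widehat{\mathbb C})}{4\pi\varepsilon}+\frac{\log\varepsilon+\gamma_E}3$$
has a finite limit $c_0$, which does not depend on the curve. So for every rectifiable $\Gamma$ the limit defining $\mathcal H$ exists, and
$$\mathcal H(\Gamma)=c_0+b(\Gamma)+c_1L+\int_0^\infty y_\Gamma(t)\frac{dt}t.\tag{23}$$

**Step 4: conclusion.** By (12), the bound $\int Y\,dg\le Lp/\pi$, and the moments of $\operatorname{diam}\mathcal B$, we have $y_\Gamma(t)\ge R(t)-O(Lt)$. If $\Gamma$ is not Weil–Petersson, Theorem 3 and (23) therefore give $\mathcal H(\Gamma)=\infty=I^L(\Gamma)$.

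If $\Gamma$ is Weil–Petersson, take the curves $\Gamma_n$ of Lemma 7. By the crossing property, almost every loop that hits $\Gamma$ hits $\Gamma_n$ for all large $n$. Every loop that misses $\Gamma$ misses $\Gamma_n$ for all large $n$.

Hence $b(\Gamma_n)\to b(\Gamma)$, with domination provided by the two discs of Step 1. By the second line of (22), $y_{\Gamma_n}(t)\to y_\Gamma(t)$ for each $t$. By (14), Lemma 7 and (17), the functions $y_{\Gamma_n}$ have a common majorant that is integrable against $dt/t$.

So (23) gives $\mathcal H(\Gamma_n)\to\mathcal H(\Gamma)$, while (18) gives $I^L(\Gamma_n)\to I^L(\Gamma)$. Wang's identity for $\Gamma_n$ passes to the limit. $\square$
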